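\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\bs}{\backslash}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title{Kleinian groups with large critical exponent are not LERF}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A group is LERF if each of its finitely generated subgroups is an intersection of finite-index subgroups. We find an absolute constant $\varepsilon>0$ such that, for every $n>3$, no discrete subgroup of $\Isom(\HH^n)$ with critical exponent greater than $n-1-\varepsilon$ is LERF. The group is not assumed to be arithmetic, of finite covolume, or finitely generated.
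\end{abstract}

\maketitle

\section{Introduction}

By a \emph{Kleinian group} we mean a discrete subgroup $\Gamma$ of the isometry group $\Isom(\HH^n)$ of real hyperbolic $n$-space. Its \emph{critical exponent} $\delta(\Gamma)\le n-1$ is the exponential growth rate of its orbits. Lattices have $\delta(\Gamma)=n-1$.

The purpose of this paper is to show that, for $n>3$, a large critical exponent is already incompatible with subgroup separability. A subgroup of $\Gamma$ is \emph{separable} if it is an intersection of finite-index subgroups, and $\Gamma$ is \emph{LERF} if every finitely generated subgroup is separable. This property is inherited by subgroups.

Lattices are LERF for $n=2$ by Hall \cite{Hall} and Scott \cite{Scott}, and for $n=3$ by Agol \cite{Agol13} and Wise \cite{Wise}. For $n>3$, Sun \cite{Sun19a,Sun19b} showed that non-trialitarian arithmetic lattices and many nonarithmetic ones are not LERF. Bogachev, Slavich and Sun \cite{BSS} settled the trialitarian case, and conjectured the same conclusion for all lattices with $n>3$. These proofs rely on totally geodesic submanifolds of finite volume, which a general Kleinian group need not have.

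Our main result is the following.

\begin{theorem}\label{main}
There is an absolute constant $\varepsilon>0$ with the following property. If $n>3$ and $\Gamma<\Isom(\HH^n)$ is a Kleinian group with $\delta(\Gamma)>n-1-\varepsilon$, then $\Gamma$ has a convex cocompact subgroup which is not LERF. In particular, $\Gamma$ is not LERF.
\end{theorem}

The case of finite covolume contains the theorem of \cite{BSS} and the conjecture made there. Theorem~\ref{main} also applies to infinite covers.

\begin{corollary}\label{cor:amenable}
Let $\Gamma<\Isom(\HH^n)$, $n>3$, be a lattice, and let $N\lhd\Gamma$ have amenable quotient. Then $N$ is not LERF.
\end{corollary}

The subgroup that we construct is also incoherent, that is, it has a finitely generated subgroup which is not finitely presented. We thus obtain a gap which does not depend on the dimension.

\begin{corollary}\label{cor:gap}
Let $n>3$. A Kleinian group $\Gamma<\Isom(\HH^n)$ which is LERF or coherent satisfies $\delta(\Gamma)\le n-1-\varepsilon$. This applies in particular if $\Gamma$ is isomorphic to a free group, a surface group or a $3$-manifold group.
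\end{corollary}

Gaps of this kind were found for classical Schottky groups by Phillips and Sarnak \cite{PS} and by Doyle \cite{Doyle}. Bowen \cite{Bowen15} obtained gaps in each even dimension for groups satisfying a vanishing condition on Betti numbers.

The proof has two parts. We first show that $\Gamma$ contains the fundamental group of a square complex of positive Euler characteristic, modelled on a fixed reflection group in $\HH^4$. Approximating a model inside a discrete group is the strategy of Bowen \cite{Bowen09} and of Kahn and Markovic \cite{KM}, and the final gluing uses Gaifullin's device of conjugating involutions \cite{Gaifullin}. We then show that such a fundamental group is not LERF. Here we use Kielak's fibring theorem \cite{Kielak}, and adapt Sun's idea \cite{Sun19a,Sun19b} of pasting fibres along a cycle with mismatched degrees. The closest earlier result to this second part is the incoherence theorem of Fisher, Linton and S\'anchez-Peralta \cite{FLS}.

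Our $\varepsilon$ is very small, and we have not determined the optimal gap, nor whether it grows with $n$. The non-separable subgroups that we find are geometrically infinite. We do not decide whether the geometrically finite subgroups of a trialitarian lattice are separable.

\section{A reflection group and its square complexes}\label{sec:model}

In this section we describe the model. Other reflection groups built from the $600$-cell can be found in \cite{DLMR}.

Let $A\subset S^3$ be the binary icosahedral group, whose $120$ elements are the vertices of the $600$-cell. The inner product of two distinct elements of $A$ is either $\cos 36^\circ$ or at most $1/2$. Fix a tetrahedral cell with vertices $v_1,\dots,v_4$ and centre $c\in S^3$, and put
$$\kappa=c\cdot v_i=\tfrac12\sqrt{1+3\cos36^\circ}=0.925\ldots,\qquad B=Ac,\qquad S=A\sqcup B.$$
Let $\Lambda$ be the bipartite graph on $S$ in which $a\in A$ and $b\in B$ are adjacent, written $a\sim b$, when $a\cdot b=\kappa$. For $s\in S$ consider the unit spacelike vector
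$$e_s=(s,\sqrt\kappa)/\sqrt{1-\kappa}\ \in\ \RR^{4,1}\subset\RR^{n,1},$$
and let $r_s\in G=\Isom(\HH^n)$ be the reflection in $e_s^\perp$. We fix a point $o\in\HH^4\subset\HH^n$ and a left-invariant Riemannian metric $d$ on $G$.

\begin{proposition}\label{prop:model}
Each vertex of $\Lambda$ has four neighbours, and their vectors $e_s$ are linearly independent. Two vertices have at most one common neighbour. The reflections $r_s$ generate a convex cocompact group, which is the right-angled Coxeter group $W$ of $\Lambda$.
\end{proposition}

\begin{proof}
Five vectors in $\RR^4$ cannot have a positive definite Gram matrix. Hence an element $x\in A\setminus\{v_1,\dots,v_4\}$ has inner product $\cos36^\circ$ with at most three of the $v_i$, and
$$x\cdot c\le (3\cos36^\circ+\tfrac12)/(4\kappa)<0.8.$$
So the neighbours of $hc\in B$ are the $hv_i$, and those of $h\in A$ are the $hv_i^{-1}c$. Both quadruples are linearly independent.

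Distinct non-adjacent $s,s'$ satisfy $s\cdot s'\le\cos36^\circ<2\kappa-1$. Since $\langle e_s,e_{s'}\rangle=(s\cdot s'-\kappa)/(1-\kappa)$, adjacent vertices have orthogonal mirrors, and all other pairs of mirrors are ultraparallel. A $4$-cycle in $\Lambda$ would give two orthogonal Lorentzian planes, which is impossible.

By the theory of reflection groups \cite{Vinberg}, the $r_s$ generate a discrete copy of $W$ with fundamental polyhedron $\{x: \langle x,e_s\rangle\le0 \text{ for all } s\}$. Every ideal point of this polyhedron lies on at most two mirrors, which are then orthogonal. It therefore belongs to the domain of discontinuity, and $W$ is convex cocompact.
\end{proof}

Call a right $W$-set $X$ \emph{admissible} if $xa\neq xb$ whenever $a\sim b$ and both move $x$. It defines a square complex $Y(X)$. The vertex set is $X$, there is an edge labelled $s$ between $x$ and $xs$ when $xs\ne x$, and there is a square for each $\langle a,b\rangle$-orbit of size four with $a\sim b$.

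Vertex links are full subgraphs of $\Lambda$. Thus the universal cover of a finite component $Y$ embeds as a convex subcomplex of the Davis complex of $W$. In particular $Y$ is aspherical, and $\pi_1Y$ is a torsion-free quasiconvex subgroup of the hyperbolic group $W$. The graph $\Lambda$ has $240$ vertices and $480$ edges. So a vertex of $Y$ which is moved by all generators contributes $1-\frac{240}2+\frac{480}4=1$ to $\chi(Y)$, and any other vertex contributes at least $-119$.

\begin{proposition}\label{prop:stable}
For each $n$ there is $\zeta>0$ with the following property. Let $\Gamma<G$ be discrete, and let $X$ be a $W$-set with a free commuting action of $\Gamma$. Assume that $\Gamma\bs X$ is finite and admissible, and that a generator moves $x$ only if it moves $\Gamma x$. Suppose that $f\colon X\to G$ is $\Gamma$-equivariant and
$$d\bigl(f(xs),f(x)r_s\bigr)<\zeta\quad\text{whenever } xs\neq x.$$
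Then the fundamental group of each component of $Y(\Gamma\bs X)$ is isomorphic to a convex cocompact subgroup of $\Gamma$.
\end{proposition}

\begin{proof}
Lift $f$ to the universal cover of a component $Y$. The lift is equivariant for a homomorphism $\pi_1Y\to\Gamma$. A geodesic edge path in this cover spells a reduced word in $W$, and so traces a uniform quasigeodesic in the orbit $Wo$. Given $\ell$, if $\zeta$ is small, the map $x\mapsto f(x)o$ sends each subpath of length $\ell$ within distance $1$ of an isometric copy of the corresponding path in $Wo$. By the local-to-global principle for quasigeodesics, this map is a quasi-isometric embedding. As $\pi_1Y$ is torsion-free, the claim follows.
\end{proof}

\section{Square complexes in Kleinian groups}\label{sec:embedding}

In this section we realise complexes of the above kind inside $\Gamma$.

\begin{theorem}\label{thm:embedding}
There is $\varepsilon>0$ such that every Kleinian group $\Gamma<\Isom(\HH^n)$ with $n>3$ and $\delta(\Gamma)>n-1-\varepsilon$ has a convex cocompact subgroup isomorphic to $\pi_1Y$, where $Y=Y(X)$ is finite and connected and $\chi(Y)>1$.
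\end{theorem}

We need two preliminary results. The first is the only place where the critical exponent is used. Give $Z=\Gamma\bs G$ its Haar measure, which may be infinite.

\begin{proposition}\label{prop:folner}
Let $\rho>0$, $0<\varepsilon\le1$ and $\delta(\Gamma)>n-1-\varepsilon$. There is a relatively compact open set $E\subset Z$ of positive measure such that $\vol(Eg\triangle E)\le8\rho\sqrt\varepsilon\,\vol E$ whenever $g\in G$ moves $o$ by at most $\rho$.
\end{proposition}

\begin{proof}
Since $\delta=\delta(\Gamma)\ge(n-1)/2$, the bottom of the spectrum of $\Gamma\bs\HH^n$ equals $\delta(n-1-\delta)<n\varepsilon$ \cite{Sullivan}. Choose a compactly supported smooth function $u$ on $\Gamma\bs\HH^n$ with $\|u\|_2=1$ and $\|\nabla u\|_2^2<n\varepsilon$, and pull it back to $Z$.

Let $h_t\in G$ be the translations along a geodesic through $o$. Averaging over directions shows that the derivative of $u$ along the flow $z\mapsto zh_t$ has norm $\|\nabla u\|_2/\sqrt n$. Hence $\|u^2(\cdot\,h_t)-u^2\|_1\le2t\sqrt\varepsilon$. Integrating over the level sets of $u^2$, we find a non-empty set $E=\{u^2>s\}$, $s>0$, for which $\omega(t)=\vol(Eh_t\triangle E)$ satisfies
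$$\int_0^{2\rho}\omega(t)\,dt\le4\rho^2\sqrt\varepsilon\,\vol E.$$
Averaging the inequality $\omega(t)\le\omega(t')+\omega(t+t')$ over $t'\in[0,\rho]$ gives the required bound for $g=h_t$. The general case follows from the Cartan decomposition, because $E$ is invariant under the stabiliser of $o$.
\end{proof}

The second result expresses the flexibility of the model. For $a\in A$, let $T_a$ be a small neighbourhood of $(r_b)_{b\sim a}$ in the manifold of quadruples $t=(t_b)_{b\sim a}$ of reflections whose mirrors are orthogonal to that of $r_a$. We think of a point of $V_a=G\times T_a$ as a framed mirror together with four mirrors crossing it. The group $G$ acts on the left on the first factor, and we have involutions
$$(g,t)a=(gr_a,t),\qquad (g,t)b=(gt_b,t)\quad(b\sim a).$$
Put $\mathcal C=\prod_{a\in A}V_a$ and $\mathcal S_b=\prod_{a\sim b}V_a$. The involution $b$ acts diagonally on $\mathcal S_b$ and descends to $G\bs\mathcal S_b$. The \emph{base point} of $\mathcal C$ is given by $g_a=1$ and $t^a_b=r_b$. We write $\|\cdot\|$ for the total variation norm of a measure.

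\begin{proposition}\label{prop:flexible}
For every $\eta>0$ there is a smooth probability measure $\mu$ on $G\bs\mathcal C$, supported in an arbitrarily small neighbourhood of the base point, whose images $\mu_b$ in $G\bs\mathcal S_b$ are smooth and satisfy $\|b_*\mu_b-\mu_b\|<\eta$ for all $b\in B$.
\end{proposition}

\begin{proof}
We work near the base point. The fixed set $\mathcal F_b$ of $b$ in $G\bs\mathcal S_b$ is the locus where the four reflections $g_at^a_bg_a^{-1}$, $a\sim b$, coincide. Choose coordinates $(u_b,v_b)$ on $G\bs\mathcal S_b$ in which $b$ acts by $(u_b,-v_b)$, so that $\mathcal F_b=\{v_b=0\}$.

We first check that $v=(v_b)_{b\in B}$ is a submersion on $G\bs\mathcal C$. Varying only the $t^a_b$ with $a\sim b$ does not change $v_{b'}$ for $b'\ne b$. It moves the four unit normals, to first order, by arbitrary vectors $x_a\in e_b^\perp\cap e_a^\perp$. These variations are transverse to the diagonal. Indeed, the $e_a$ are linearly independent, so for any $y_a\in e_b^\perp$ there is $y\in e_b^\perp$ with $\langle y_a-y,e_a\rangle=0$ for all $a\sim b$.

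Next, the projection $\{v=0\}\to\mathcal F_b$ is a submersion, because it has a smooth local section. A point of $\mathcal F_b$ prescribes mirrors for $b$, for its neighbours, and for the vertices at distance two from $b$. Each of the latter is prescribed only once, since $\Lambda$ has no $4$-cycles. For each remaining $a$, choose a framed mirror orthogonal to the mirrors already assigned to its neighbours. Then, for each remaining $b'$, choose a mirror orthogonal to the mirrors of its four neighbours. By the linear independence in Proposition~\ref{prop:model}, these choices can be made smoothly.

Complete $v$ to coordinates $(p,v)$, and let $\mu$ have density $\varphi(p)\prod_b\psi_b(v_b)$. Here $\varphi$ is a fixed bump function of small support and the $\psi_b$ are even bump functions. For small $v$, the map $p\mapsto u_b(p,v)$ is a submersion. So the image $\varphi_{b,v}$ of $\varphi$ is a smooth density depending continuously on $v$. As the supports of the $\psi_b$ shrink, $\|\mu_b-\varphi_{b,0}\otimes\psi_b\|$ tends to zero, and $\varphi_{b,0}\otimes\psi_b$ is $b$-invariant.
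\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embedding}]
Let $\eta>0$ be a small number, to be chosen in terms of $\Lambda$ alone. The constants implicit in $O(\cdot)$ also depend only on $\Lambda$. Let $\rho$ exceed by $1$ the largest displacement of $o$ by a reflection $r_s$, and choose $\varepsilon\le1$ with $8\rho\sqrt\varepsilon\le\eta$. None of this depends on $n$. Take $E$ and $\mu$ from Propositions~\ref{prop:folner} and~\ref{prop:flexible}, with the support of $\mu$ small compared to $1$ and to $\zeta$.

\smallskip
\emph{Step 1: an almost invariant measure.}
Represent points of $G\bs\mathcal C$ by tuples $(g_a,t^a)$ with one chosen $g_a$ equal to $1$. Let $m$ be the law of $(zg_a,t^a)_{a\in A}\in\Gamma\bs\mathcal C$, where $(g_a,t^a)$ has law $\mu$, and $z$ is independent with the uniform law $\nu$ on $E$. Let $m_b$ be the image of $m$ in $\Gamma\bs\mathcal S_b$; it is absolutely continuous.

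Using the frame of one neighbour $a$ of $b$, identify $\Gamma\bs\mathcal S_b$ with $Z\times(G\bs\mathcal S_b)$. Proposition~\ref{prop:folner} gives $\|m_b-\nu\otimes\mu_b\|\le\eta$. The involution $b$ multiplies the first coordinate by $t^a_b$, which is a function of the second coordinate. Therefore
\begin{equation}\label{eq:invariant}
\|b_*m_b-m_b\|\le4\eta.
\end{equation}

\smallskip
\emph{Step 2: discretisation.}
Let $\varrho>0$ be very small; it may depend on $\Gamma$, $E$ and $\mu$. In particular, the sets of diameter less than $\varrho$ considered below lift canonically from $Z$ to $G$. Let $\mu_a$ be the law of $t^a$. Partition its support, up to a null set, into finitely many sets $\tau$ of positive measure and diameter less than $\varrho$, and pick $t^\tau\in\tau$.

Fix $a$ and $\tau$. For $b\sim a$, the four-group $\langle r_a,t_b^\tau\rangle$ acts on $Z$, and it acts freely outside a null set because $\Gamma$ is countable. Choose a finite family $\mathcal P_b$ of disjoint Borel sets of diameter less than $\varrho$, freely permuted by this group, which covers $E$ up to measure $\eta\vol E$. Intersect the common refinement of the four families with $E\cap Er_a$. Cut its atoms, $r_a$-equivariantly, into \emph{cells} of a common tiny measure $\upsilon$, and discard the remainders. The union $E'\subset E$ of the cells satisfies $\vol(E\setminus E')=O(\eta)\vol E$.

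For each $P\in\mathcal P_b$, match as many cells in $P$ as possible with cells in $Pt_b^\tau$, symmetrically and compatibly with $r_a$. The unmatched cells have total measure at most $\vol(E'\triangle E't_b^\tau)=O(\eta)\vol E$.

A \emph{state} of type $(a,\tau)$ is a set $\omega=\widetilde c\times\tau\subset V_a$, where $\widetilde c\subset G$ is a lift of a cell $c$. Put $\omega a=\widetilde c\,r_a\times\tau$. If $c\subset P\in\mathcal P_b$ is matched and $\widetilde c\subset\widetilde P$, define $\omega b$ using the lift of its partner which lies in $\widetilde Pt_b^\tau$. Otherwise put $\omega b=\omega$. These involutions commute with $\Gamma$, and $a$ commutes with each $b\sim a$. If $\omega b\ne\omega$, then $\omega,\omega a,\omega b,\omega ab$ lie in distinct $\Gamma$-orbits.

From now on, totals are taken over $\Gamma$-orbits. The \emph{capacity} of a state of type $(a,\tau)$ is $\capa(\omega)=\upsilon\,\mu_a(\tau)/\vol E$. For each $a$, the total capacity is at most $1$.

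A \emph{full chamber} is a tuple of states $(\omega_a)_{a\in A}$ in which each $\omega_a$ is moved by all $b\sim a$. Its \emph{weight} is $m(\prod\omega_a)$, and we keep only the finitely many orbits of positive weight. Their total weight is $1-O(\eta)$, and the full chambers containing a state $\omega$ have weight at most $\capa(\omega)$ altogether.

A \emph{full $b$-side} is a tuple $\mathbf s=(\omega_a)_{a\sim b}$ of states moved by $b$. Let $w(\mathbf s)$ be the weight of all full chambers extending it. We claim that, for small $\varrho$,
\begin{equation}\label{eq:balance}
\sum_{\mathbf s}|w(\mathbf sb)-w(\mathbf s)|=O(\eta).
\end{equation}
Viewing $\mathbf s$ as a subset of $\Gamma\bs\mathcal S_b$, we may replace $w$ by $m_b$ at a cost $O(\eta)$. The set $\mathbf sb$ has the same volume as the true image of $\mathbf s$ under the involution $b$, and the union of these two sets has diameter tending to $0$ with $\varrho$. Approximating the density of $m_b$ in $L^1$ by a compactly supported continuous function, we see that \eqref{eq:balance} follows from \eqref{eq:invariant}.

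\smallskip
\emph{Step 3: a pointwise estimate.}
For a state $\omega$ of type $(a,\tau)$ and $b\sim a$, put
$$\Delta_b(\omega)=\sum_{\mathbf s\ni\omega}|w(\mathbf sb)-w(\mathbf s)|.$$
Fix a large integer $\ell$. We will decrease the weights, losing at most $C_\ell\eta$ in total, so that
\begin{equation}\label{eq:pointwise}
\Delta_b(\omega)\le5\capa(\omega)/\ell\quad\text{for all $\omega$ and $b$}.
\end{equation}
Here $C_\ell$ depends only on $\ell$ and $\Lambda$.

Let $\Omega_0$ be the set of states with $\Delta_b(\omega)>\capa(\omega)/\ell$ for some $b$. By \eqref{eq:balance}, its capacity is $O(\ell\eta)$. Given $\Omega_k$, let $\Omega_k^+$ consist of its elements and their images $\omega b$. Call a full chamber \emph{$k$-bad} if it contains a state of $\Omega_k^+$. Obtain $\Omega_{k+1}$ from $\Omega_k^+$ by adding each state $\omega$ for which the $k$-bad chambers containing $\omega$ weigh more than $\capa(\omega)/\ell$. Then $\capa(\Omega_{k+1})=O(\ell)\capa(\Omega_k)$.

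Multiply the weight of each full chamber by the proportion $\theta$ of indices $k\in\{0,\dots,\ell-1\}$ for which it is not $k$-bad. Only $(\ell-1)$-bad chambers are affected, so the loss is at most $C_\ell\eta$.

To check \eqref{eq:pointwise}, let $k<\ell$ be least such that $\omega$ or $\omega b$ lies in $\Omega_k$, and put $k=\ell$ if there is no such index. All chambers containing $\omega$ or $\omega b$ have $\theta\le k/\ell$. This proves \eqref{eq:pointwise} if $k\le1$. If $k\ge2$, then neither state is in $\Omega_{k-1}$. So these chambers have $\theta\ge(k-1)/\ell$, apart from some of total weight at most $2\capa(\omega)/\ell$. Their new weights thus differ from $k/\ell$ times the old ones by at most $4\capa(\omega)/\ell$ in total. Since $\omega\notin\Omega_0$, we get \eqref{eq:pointwise}.

\smallskip
\emph{Step 4: partial chambers.}
We now also allow chambers in which states are given only for some $a\in A$. The \emph{$b$-side} of a chamber is the tuple of its states indexed by neighbours of $b$.

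Whenever $w(\mathbf sb)>w(\mathbf s)$, add the full $b$-side $\mathbf s$ itself as a chamber, with weight $w(\mathbf sb)-w(\mathbf s)$. Its $b'$-sides for $b'\ne b$ have at most one entry, by Proposition~\ref{prop:model}. So each full $b$-side $\mathbf s$ now occurs with the same weight as $\mathbf sb$. By \eqref{eq:pointwise}, each state occurs with weight at most $(1+20/\ell)\capa(\omega)$. Add chambers consisting of a single state until equality holds for every state.

The chambers that are not full weigh at most $120\,(20/\ell+C_\ell\eta+O(\eta))$ in total. Choose $\ell$ and then $\eta$ so that their share of the total weight is less than $1/240$.

Before adding the partial chambers, we may perturb the weights and the levels $(1+20/\ell)\capa(\omega)$ to rational numbers. Clearing denominators, we get a free $\Gamma$-set $X_0$ of chambers, counted with multiplicity, with finitely many orbits and these properties:
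\begin{enumerate}
\item[(i)] the proportion of chambers which are not full is less than $1/240$;
\item[(ii)] all states of a given type lie in the same number of chambers;
\item[(iii)] each $b$-side $\mathbf s$ occurs as often as $\mathbf sb$.
\end{enumerate}
Every $b$-side is full or has at most one entry. For sides with one entry, (iii) follows from (ii) and the case of full sides.

\smallskip
\emph{Step 5: gluing.}
By (iii), there is a $\Gamma$-equivariant involution $\sigma_b$ of $X_0$ which sends a chamber with $b$-side $\mathbf s$ to one with $b$-side $\mathbf sb$, and fixes it if $\mathbf sb=\mathbf s$. Let $I_a$ be the set of $\Gamma$-equivariant involutions of $X_0$ which fix the chambers with no $a$-state, and send a chamber with $a$-state $\omega$ to one with $a$-state $\omega a$. This set is finite, and it is non-empty by (ii). For $b\sim a$ it is invariant under conjugation by $\sigma_b$, because $\omega bab=\omega a$.

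Following \cite{Gaifullin}, we let the generators act on $X=X_0\times\prod_aI_a$. Put $(x,\iota)a=(\iota_ax,\iota)$. If $\sigma_bx=x$, let $b$ fix $(x,\iota)$. Otherwise put
$$(x,\iota)b=(\sigma_bx,\iota'),\qquad \iota'_a=\begin{cases}\sigma_b\iota_a\sigma_b&\text{if }a\sim b,\\ \iota_a&\text{otherwise.}\end{cases}$$
Let $a\sim b$. If $x$ has no $a$-state, then $a$ fixes both $(x,\iota)$ and $(x,\iota)b$. If its $a$-state is fixed by $b$, then $b$ fixes both $(x,\iota)$ and $(x,\iota)a$. In the remaining case, both $ab$ and $ba$ send $(x,\iota)$ to $(\sigma_b\iota_ax,\iota')$. Hence $X$ is a $W$-set.

By Step 2, $\Gamma\bs X$ is admissible, and a generator that moves a point also moves its $\Gamma$-orbit. Choose $f(x,\iota)\in G$ equivariantly in the lifted cell of one of the states of $x$. All lifted cells of a chamber are close to each other. A generator $s$ that moves the chamber sends at least one of them close to its translate by $r_s$. As $\varrho$ and the support of $\mu$ are small, Proposition~\ref{prop:stable} applies.

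Finally, points coming from full chambers are moved by all generators. By (i), some component $Y$ of $Y(\Gamma\bs X)$ has a proportion less than $1/240$ of other vertices. Then $\chi(Y)$ is more than half the number of vertices, and so $\chi(Y)>1$.
\end{proof}

\section{Fibred subgroups}\label{sec:fibred}

In this section we forget about $\Gamma$ and prove the following.

\begin{theorem}\label{thm:notlerf}
If $Y=Y(X)$ is finite and connected and $\chi(Y)>1$, then $\pi_1Y$ is not LERF.
\end{theorem}

We first recall our tools. The group $W$ is virtually RFRS \cite{Agol08}, and subgroups of RFRS groups are RFRS. Quasiconvex subgroups of $W$ are separable and are virtual retracts \cite{Haglund}.

The following facts can be found in \cite{Kielak}. If $L$ is RFRS, then $\QQ L$ embeds in the Linnell skew field $\DD(L)$. For $H<L$ we have $\DD(H)\subset\DD(L)$, and $\dim H_i(H;\DD(L))$ is the $L^2$-Betti number $b_i^{(2)}(H)$. If $\phi\colon H\to\ZZ$ is non-zero with kernel $N$, then $\DD(H)$ is the Ore localisation of the twisted Laurent polynomial ring $\DD(N)[t^{\pm1}]$. Since localisation is flat,
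\begin{equation}\label{eq:ore}
H_i(N;\DD(L))\to H_i(H;\DD(L))\quad\text{is onto.}
\end{equation}
The \emph{Novikov rings} $\widehat{\QQ H}^{\pm}$ consist of the Laurent series in $t^{\pm1}$ with coefficients in $\QQ N$. If $H$ is finitely generated, Sikorav's theorem says that $N$ is finitely generated exactly when $H_1(H;\widehat{\QQ H}^{\pm})=0$ for both signs. This is an open condition on $\phi$ up to scaling \cite{BNS}.

We will use the following consequence of \cite[Theorem 5.2]{Kielak}.

\begin{proposition}\label{prop:kielak}
Let $L$ be a non-trivial finitely generated RFRS group. Let $C_*$ be a chain complex of free $\QQ L$-modules such that $C_i$ is finitely generated and $H_i(\DD(L)\otimes C_*)=0$ for $i\le k$. Then there are a finite-index subgroup $L'$ and an epimorphism $L'\to\ZZ$ such that $H_i(\widehat{\QQ L'}^{\pm}\otimes_{\QQ L'}C_*)=0$ for $i\le k$ and both signs.
\end{proposition}

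Our first step shows that the second $L^2$-homology is carried by subgroups with $b_1^{(2)}=0$.

\begin{proposition}\label{prop:carry}
Let $L$ be RFRS, let $\DD=\DD(L)$, and let $\Pi_0<L$ be the fundamental group of a finite aspherical $2$-complex. Then $\Pi_0$ has a finite-index subgroup all of whose finite-index subgroups $\Pi$ have the following property. There are finitely generated non-free subgroups $R_1,\dots,R_k<\Pi$ with $b_1^{(2)}(R_j)=0$, and a decomposition $H_2(\Pi;\DD)=U_1\oplus\dots\oplus U_k$, such that:
\begin{enumerate}
\item[\textnormal{(i)}] $U_j$ lies in the image of $H_2(R_j;\DD)$;
\item[\textnormal{(ii)}] for every $H<\Pi$, the image of $H_2(H;\DD)$ lies in the sum of those $U_j$ for which $H$ meets some conjugate of $R_j$ non-trivially.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume $\Pi_0\ne1$. Let $C_*$ be the rational chain complex of the universal cover. Choose orbits of edges which give a basis of $\DD(\Pi_0)\otimes(C_1/\partial C_2)$, and let $F\subset C_1$ be the free submodule that they span.

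Apply Proposition~\ref{prop:kielak} to the two-term complex $C_2\to C_1/F$. For a finite-index subgroup $\Pi$ and a non-zero $\phi\colon\Pi\to\ZZ$, the map $C_2\oplus F\to C_1$ becomes onto over both Novikov rings. This remains true for all further finite-index subgroups. Put $N=\ker\phi$.

The Novikov rings and $\DD(\Pi)$ embed in the skew fields $\DD(N)((t^{\pm1}))$. Over these, a basis of $F$ spans $C_1/\partial C_2$. By multiplicativity of $L^2$-Betti numbers, the rank of $F$ equals the dimension of this space, so the basis remains independent. Each $x\in C_1$ can therefore be written as
$$x=\partial c^{\pm}+\lambda^{\pm}(x),$$
with $c^\pm$ and $\lambda^\pm(x)$ in the completions of $C_2$ and $F$, and with $\lambda^\pm(x)$ unique. The maps $\lambda^\pm$ are $\QQ\Pi$-linear and vanish on $\partial C_2$.

Use $\phi$ to assign heights to cells. The series $\lambda^+(x)$ and $c^+$ have finitely many terms below any given height, and $\lambda^-(x)$ and $c^-$ have finitely many above it. Truncating at height zero, we define a $\QQ N$-linear map
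$$\alpha\colon C_1\to F,\qquad\alpha(x)=\lambda^+(x)_{<0}+\lambda^-(x)_{\ge0}.$$
If $x$ is an edge of very negative height, then $\lambda^-(x)_{\geq 0}=0$, and
$$x-\alpha(x)-\partial(c^+_{<0})=\partial(c^+_{\ge0})+\lambda^+(x)_{\ge0}.$$
The heights on the left are uniformly bounded above, and those on the right are uniformly bounded below. A symmetric statement holds for very positive heights, and the other edges form finitely many $N$-orbits. Hence there is a bounded interval of heights such that $x-\alpha(x)$ is always homologous to a chain supported there.

In the infinite cyclic cover, choose a finite connected subcomplex containing a base vertex and all edges with heights in this interval. Let $J<N$ be the image of its fundamental group. In the universal cover, collapse each component of its preimage to a point. The resulting vertex set $\mathcal V$ is the union of $N/J$ and a free $N$-set. The boundary map $\bar\partial\colon C_1\to\QQ\mathcal V$ satisfies $\bar\partial=\bar\partial\alpha$.

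For $g\in N$, let $x_g$ be a path from the base vertex $v$ to $gv$. Then $g\mapsto\alpha(x_g)$ is a derivation $N\to F$. Let $P<N$ be finitely generated and one-ended. Then $H^1(P;F)=H^0(P;F)=0$, so there is a unique $\xi\in F$ with $\alpha(x_g)=(g-1)\xi$ for $g\in P$. Applying $\bar\partial$, we see that $P$ fixes the vector $v-\bar\partial\xi\in\QQ\mathcal V$, whose coefficients sum to $1$.

By the theorems of Kurosh and Stallings, two finitely generated one-ended subgroups of $N$ with non-trivial intersection generate a one-ended group. So the finitely generated one-ended subgroups containing $P$ form a directed family; let $M$ be their union. They all give the same $\xi$. Thus $M$ has a finite orbit in $N/J$, and a finite-index subgroup $M_0<M$ lies in a conjugate of $J$.

Being a directed union of one-ended groups, $M_0$ lies in a conjugate $J'$ of a one-ended Grushko factor of $J$. Since $J'$ meets $P$ non-trivially, $J'\subset M$. Hence $M$ is finitely generated, and it is determined by $J'$. We conclude that every finitely generated one-ended subgroup of $N$ lies in a unique maximal one, and that the maximal ones form finitely many $N$-conjugacy classes $[M]$.

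In any finitely generated subgroup of $N$ containing representatives of these classes, they are distinct one-ended Grushko factors, up to conjugacy. Every other one-ended factor is conjugate in $N$ into one of them. Passing to the direct limit gives
$$H_2(N;\DD)=\bigoplus_{[M]}H_2(M;\DD).$$
By \eqref{eq:ore} and the Wang sequence, $H_2(\Pi;\DD)$ is the space of coinvariants of $\Pi/N\cong\ZZ$ acting on this sum. Let $M_1,\dots,M_k$ represent the $\Pi$-conjugacy classes, and let $U_j$ be the image of $H_2(M_j;\DD)$. Then $H_2(\Pi;\DD)=\bigoplus U_j$.

As there are finitely many classes $[M]$, some $u_j\in\Pi\setminus N$ normalises $M_j$. The group $R_j=M_j\rtimes\langle u_j\rangle$ is not free and satisfies (i). It has $b_1^{(2)}=0$ because $M_j$ is finitely generated.

For (ii), use \eqref{eq:ore} to replace $H$ by $H\cap N$. The homology $H_2(H\cap N;\DD)$ is spanned by classes from finitely generated one-ended subgroups, and each of these lies in a conjugate of some $M_j$.
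\end{proof}

The next proposition produces the non-separable subgroup.

\begin{proposition}\label{prop:spiral}
Let $L<W$ be quasiconvex and RFRS. Suppose that $L$ acts on a tree without inversions, and that an edge $e=[v_1,v_2]$ has quasiconvex stabiliser $D$. For $i=1,2$, let $R_i$ be a finitely generated subgroup fixing $v_i$, with $b_1^{(2)}(R_i)=0$, and containing an element $u_i\neq1$ with $\langle u_i\rangle\cap D=1$. If $R_1\cap R_2\ne1$, then $L$ is not LERF.
\end{proposition}

\begin{proof}
Take $1\neq\gamma\in R_1\cap R_2\subset D$. Apply Proposition~\ref{prop:kielak}, with $k=1$, to the direct sum of the complexes induced from free resolutions for $R_1$, $R_2$ and $\langle\gamma\rangle$. The Novikov ring of a subgroup is a direct summand of that of the ambient group, as a bimodule over the group ring of the subgroup. So Sikorav's theorem applies. After intersecting everything with a finite-index subgroup, and replacing $\gamma$ and the $u_i$ by powers, we obtain $\phi\colon L\to\ZZ$ with $\phi(\gamma)\ne0$ and with $R_i\cap\ker\phi$ finitely generated.

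By Gitik's ping-pong theorem \cite[Theorem 1]{Gitik}, a finite-index subgroup $D_1<D$ and a non-trivial power $g_1$ of $u_1$ generate a quasiconvex free product $D_1*\langle g_1\rangle$. This is a virtual retract of $L$, and it contains $D_1*g_1D_1g_1^{-1}*\langle g_1^2\rangle$ with index two. Put $g_2=u_2$. Using the retraction and the separability of $D$ and $D_1$, we find a finite-index normal subgroup $L'\lhd L$ and a homomorphism $\psi\colon L'\to\ZZ$ such that $g_1,g_2\notin L'D$ and
$$\psi(x)=0,\qquad\psi(g_1xg_1^{-1})=\phi(x)\qquad\text{for all }x\in D'=D\cap L'.$$

Replace $\gamma$ by a power in $L'$, and put $c=\phi(\gamma)$ and $R_i'=R_i\cap L'$. For an integer $p>|c|$, consider the characters $\phi_1=p\phi+\psi$ and $\phi_2=\phi$ of $L'$. If $p$ is large, both groups $N_i=R_i'\cap\ker\phi_i$ are finitely generated. Put $\gamma_i=g_i\gamma g_i^{-1}\in R_i'$ and $s=g_1g_2^{-1}$, and let
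$$H=\langle N_1,N_2,s\rangle.$$
There is an element $y\in N_2\setminus D$, since $\langle N_2,\gamma\rangle$ has finite index in $R_2$ and no power of $u_2$ lies in $D$. We show that $w=\gamma_1y\gamma_1^{-1}$ cannot be separated from $H$, and that $w\notin H$.

Let $K$ be a finite-index subgroup of $L$ containing $H$. We have $\gamma_2^j\gamma^{-j}\in N_2$ and $s\gamma_2s^{-1}=\gamma_1$. So $\gamma^j\in K$ if and only if $\gamma_1^j\in K$. Thus $\gamma$ and $\gamma_1$ have the same order in the finite cyclic group $R_1'/(K\cap R_1')$, and they generate the same subgroup of it. Write $\gamma_1=k\gamma^j$ with $k\in K$. Since $\gamma$ normalises $N_2$, we get $w=k(\gamma^jy\gamma^{-j})k^{-1}\in K$.

Now let $M_i\supset N_i$ be the stabiliser of $v_i$ in $\ker\phi_i$, and put $D_0=D'\cap\ker\phi$. In $M_i$, the stabilisers of $e$ and $g_ie$ are $D_0$ and $g_iD_0g_i^{-1}$. These two edges are in different $M_i$-orbits because $g_i\notin L'D$. Moreover, $s$ takes $g_2e$ to $g_1e$. These data define an immersion of a graph of groups with two vertices and two edges \cite{Bass}. Hence $\langle M_1,M_2,s\rangle\supset H$ preserves a subtree whose edges at $v_1$ are exactly those of $M_1e\cup M_1g_1e$.

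The edge $\gamma_1e$ is not among them. It is not in $M_1g_1e$ because $g_1\notin L'D$. It is not in $M_1e$ because $\phi_1(D')\subset p\ZZ$, whereas $\phi_1(\gamma_1)=(p+1)c\notin p\ZZ$. If $w$ were in $H$, it would preserve the subtree and fix $\gamma_1v_2$, so it would fix $\gamma_1e$. This contradicts $y\notin D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:notlerf}]
The group $\pi_1Y$ is infinite, so $b_2^{(2)}(Y)\ge\chi(Y)>0$. Let $4q$ be the ratio of $b_2^{(2)}(Y)$ to the number of squares; it does not change in finite covers. Choose an integer $K$ with $(1-q)^K<1/4$.

A \emph{wall} is a hyperplane dual to edges labelled by some $a\in A$. Each square is crossed by exactly one wall. To \emph{cut} a wall is to remove the open edges and squares that it crosses. The result is again a complex of the form considered in Section~\ref{sec:model}, so its components are aspherical and have quasiconvex fundamental groups.

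\smallskip
\emph{Step 1: few walls give a free group.}
For $a\in A$, let $C_a=\langle b: b\sim a\rangle$, and let $\mathrm{pr}_a\colon W\to C_a$ be the retraction killing the other generators. Choose a finite quotient $\overline C_a$ of $C_a$ whose kernel acts trivially on $X$, lies in $[C_a,C_a]$, and has no non-trivial element of length at most $4K$. Replace $Y$ by the cover defined by the homomorphism $W\to(\ZZ/2)^S\times\prod_a\overline C_a$.

The squares crossed by a wall now form the product of an interval with a graph of girth greater than $4K$. We call the two boundary copies of this graph \emph{rails}. Distinct rails of the same type $a$ are disjoint.

Suppose that rails of types $a\ne a'$ pass through a vertex $x$. By the choice of the $\overline C_a$, the endpoint of a path from $x$ in the first rail depends only on the image in $\overline C_a$ of the word that it spells. If the endpoint also lies on the second rail, this image belongs to the image of $\mathrm{pr}_a(C_{a'})$, which has order at most two. So two rails share at most one edge.

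Suppose that all but at most $K$ walls are cut. In each remaining wall, all but at most $4K$ squares have a free edge in a rail, and can be collapsed. The other squares correspond to a forest in the wall, and can be collapsed in turn. Thus every component has free fundamental group.

Let $T$ be the tree dual to the walls in the universal cover. The \emph{support} of a finitely generated subgroup of $\pi_1Y$ is the set of walls of $Y$ onto which the edges of a minimal invariant subtree project. We have shown that a non-free subgroup has more than $K$ walls in its support.

\smallskip
\emph{Step 2: random cuts.}
For a finite cover $Y^*$ of $Y$ and a set $\mathcal E$ of walls of $Y$, let $Y^*_{\mathcal E}$ be obtained by cutting all the preimages of these walls. There are finitely many sets $\mathcal E$, and quasiconvex subgroups are separable. So we can choose $Y^*$ such that $L=\pi_1Y^*$ is RFRS and the conclusion of Proposition~\ref{prop:carry} holds for every component of every $Y^*_{\mathcal E}$.

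Put $\DD=\DD(L)$. Let $\mathcal Z(\mathcal E)$ be the space of cellular $2$-cycles with coefficients in $\DD$ which are supported in $Y^*_{\mathcal E}$, and put $\beta=\dim\mathcal Z(\emptyset)>0$. Proposition~\ref{prop:carry} writes $\mathcal Z(\mathcal E)$ as a direct sum of subspaces $U_j(\mathcal E)$, with associated groups $R_j(\mathcal E)$. The support of each of these groups consists of more than $K$ walls, none of which is in $\mathcal E$.

Choose disjoint sets $\mathcal E_1,\mathcal E_2$ at random, putting each wall independently in $\mathcal E_1$ with probability $q$, in $\mathcal E_2$ with probability $q$, and otherwise in neither. Removing a square lowers the dimension of the space of cycles by at most one. So the expected dimension of $\mathcal Z(\mathcal E_1\cup\mathcal E_2)$ is at least $\beta/2$.

Let $\mathcal Z_1$ be the sum of those $U_j(\mathcal E_1)$ for which the support of $R_j(\mathcal E_1)$ misses $\mathcal E_2$, and define $\mathcal Z_2$ symmetrically. Conditioning on $\mathcal E_i$, we see that the expected dimension of $\mathcal Z_i$ is at most $(1-q)^K\beta<\beta/4$.

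We can therefore fix $\mathcal E_1,\mathcal E_2$ with $\mathcal Z(\mathcal E_1\cup\mathcal E_2)\not\subset\mathcal Z_1+\mathcal Z_2$. Some summand $U_j(\mathcal E_1\cup\mathcal E_2)$ then lies in neither $\mathcal Z_1$ nor $\mathcal Z_2$. Let $R$ be its associated group.

\smallskip
\emph{Step 3: two overlapping subgroups.}
Let $D\supset R$ be the fundamental group of the corresponding component of $Y^*_{\mathcal E_1\cup\mathcal E_2}$. Let $L_i\supset D$ be that of the component of $Y^*_{\mathcal E_i}$ containing it. By parts (i) and (ii) of Proposition~\ref{prop:carry}, $R$ meets non-trivially a conjugate $R'<L_1$ of some $R_j(\mathcal E_1)$ whose support meets $\mathcal E_2$. The group $R'$ has an element whose axis in $T$ crosses an edge lying over $\mathcal E_2$. No non-trivial power of this element lies in $D$.

Put $Q_1=\langle R,R'\rangle<L_1$. Then $b_1^{(2)}(Q_1)=0$, by an argument of Peterson and Thom \cite{PT}. Indeed, a derivation $Q_1\to\DD$ is inner on $R$ and on $R'$. The two elements of $\DD$ which define it agree, because $R\cap R'\neq1$ and $\DD$ has no zero divisors. In the same way we obtain $Q_2<L_2$ containing $R$.

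Finally, remove from $T$ the open edges lying over $\mathcal E_1$, or those lying over $\mathcal E_2$. This gives two families of disjoint subtrees. Together they cover $T$, since $\mathcal E_1\cap\mathcal E_2=\emptyset$, and so their nerve is a tree. The group $L$ acts on it, and it has an edge with stabiliser $D$ whose endpoints have stabilisers $L_1$ and $L_2$. Proposition~\ref{prop:spiral}, applied to $Q_1$ and $Q_2$, shows that $L$ is not LERF. Neither is $\pi_1Y$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

It remains to combine the two previous sections.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\varepsilon$ be the constant of Theorem~\ref{thm:embedding}. If $\delta(\Gamma)>n-1-\varepsilon$, then $\Gamma$ has a convex cocompact subgroup isomorphic to $\pi_1Y$ with $\chi(Y)>1$. This subgroup is not LERF by Theorem~\ref{thm:notlerf}, and hence neither is $\Gamma$.
\end{proof}

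\begin{proof}[Proof of Corollary~\ref{cor:amenable}]
A normal subgroup with amenable quotient has the same critical exponent as the ambient group \cite{Roblin}. So $\delta(N)=n-1$, and Theorem~\ref{main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
For LERF groups this is Theorem~\ref{main}. By \cite{FLS}, a finitely generated virtually RFRS group of cohomological dimension at most two is coherent only if $b_2^{(2)}=0$. So the subgroup $\pi_1Y$ given by Theorem~\ref{thm:embedding} is incoherent, and so is every group containing it. Free groups, surface groups and $3$-manifold groups are coherent \cite{Scott73}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol08} I.~Agol, \emph{Criteria for virtual fibering}, J. Topol. 1 (2008).

\bibitem{Agol13} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. 18 (2013).

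\bibitem{Bass} H.~Bass, \emph{Covering theory for graphs of groups}, J. Pure Appl. Algebra 89 (1993).

\bibitem{BNS} R.~Bieri, W.~D.~Neumann and R.~Strebel, \emph{A geometric invariant of discrete groups}, Invent. Math. 90 (1987).

\bibitem{BSS} N.~Bogachev, L.~Slavich and H.~Sun, \emph{Arithmetic trialitarian hyperbolic lattices are not LERF}, arXiv:2310.20611.

\bibitem{Bowen09} L.~Bowen, \emph{Free groups in lattices}, Geom. Topol. 13 (2009).

\bibitem{Bowen15} L.~Bowen, \emph{Cheeger constants and $L^2$-Betti numbers}, Duke Math. J. 164 (2015).

\bibitem{DLMR} S.~Douba, G.-S.~Lee, L.~Marquis and L.~Ruffoni, \emph{Convex cocompact groups in real hyperbolic spaces with limit set a Pontryagin sphere}, arXiv:2502.09470.

\bibitem{Doyle} P.~G.~Doyle, \emph{On the bass note of a Schottky group}, Acta Math. 160 (1988).

\bibitem{FLS} S.~P.~Fisher, M.~Linton and P.~S\'anchez-Peralta, \emph{Coherent RFRS groups}, arXiv:2603.16763.

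\bibitem{Gaifullin} A.~Gaifullin, \emph{Universal realisators for homology classes}, Geom. Topol. 17 (2013).

\bibitem{Gitik} R.~Gitik, \emph{Ping-pong on negatively curved groups}, J. Algebra 217 (1999).

\bibitem{Haglund} F.~Haglund, \emph{Finite index subgroups of graph products}, Geom. Dedicata 135 (2008).

\bibitem{Hall} M.~Hall, \emph{Coset representations in free groups}, Trans. Amer. Math. Soc. 67 (1949).

\bibitem{KM} J.~Kahn and V.~Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. 175 (2012).

\bibitem{Kielak} D.~Kielak, \emph{Residually finite rationally solvable groups and virtual fibring}, J. Amer. Math. Soc. 33 (2020).

\bibitem{PT} J.~Peterson and A.~Thom, \emph{Group cocycles and the ring of affiliated operators}, Invent. Math. 185 (2011).

\bibitem{PS} R.~S.~Phillips and P.~Sarnak, \emph{The Laplacian for domains in hyperbolic space and limit sets of Kleinian groups}, Acta Math. 155 (1985).

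\bibitem{Roblin} T.~Roblin, \emph{Un th\'eor\`eme de Fatou pour les densit\'es conformes avec applications aux rev\^etements galoisiens en courbure n\'egative}, Israel J. Math. 147 (2005).

\bibitem{Scott73} P.~Scott, \emph{Finitely generated $3$-manifold groups are finitely presented}, J. London Math. Soc. 6 (1973).

\bibitem{Scott} P.~Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. 17 (1978).

\bibitem{Sullivan} D.~Sullivan, \emph{Related aspects of positivity in Riemannian geometry}, J. Differential Geom. 25 (1987).

\bibitem{Sun19a} H.~Sun, \emph{NonLERFness of arithmetic hyperbolic manifold groups and mixed $3$-manifold groups}, Duke Math. J. 168 (2019).

\bibitem{Sun19b} H.~Sun, \emph{Geometrically finite amalgamations of hyperbolic $3$-manifold groups are not LERF}, Proc. Lond. Math. Soc. 118 (2019).

\bibitem{Vinberg} E.~B.~Vinberg, \emph{Hyperbolic reflection groups}, Russian Math. Surveys 40 (1985).

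\bibitem{Wise} D.~T.~Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton University Press, 2021.

\end{thebibliography}

\end{document}
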